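\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{propo}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\La}{\Lambda}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\Cov}{\operatorname{Cov}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Ising spin clusters do not percolate at their threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the percolation of plus spins in the Ising model on $\Zd$, $d\ge3$, at inverse temperature $\beta$ and external field $h$. Higuchi proved that in the plane, above the critical temperature, there is no infinite plus cluster at the threshold field $h_c(\beta)$. We prove this in every dimension $d\ge 3$. More precisely, at every point $(\beta,h)\neq(\beta_c,0)$, percolation of plus spins in the minus state is characterized by a local condition. It follows that the percolation probability is continuous on $\{\beta<\beta_c\}\cup\{h\ne0\}$ and that $h_c(\beta)$ is the limit of the slab thresholds. The main tool is a gluing inequality for spin clusters, valid on every finite graph.
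\end{abstract}

\maketitle

\section{Introduction}

\subsection{Percolation of spins in the Ising model}

Fix $d\ge3$. We write $|\cdot|$ for the supremum norm, $\La_n(x)=\{y\in\Zd:|y-x|\le n\}$, $\La_n=\La_n(0)$ and $\partial\La_n=\La_n\setminus\La_{n-1}$.

Let $\beta\ge0$ and $h\in\R$. For a finite set $F\subset\Zd$ and $\xi\in\{-1,+1\}^{\Zd}$, the Ising measure $\mu^\xi_F$ is carried by the configurations $\sigma$ that agree with $\xi$ off $F$, and gives them weights proportional to
$$\exp\Big(\beta\sum_{\{x,y\}\cap F\ne\varnothing}\sigma_x\sigma_y+h\sum_{x\in F}\sigma_x\Big).$$
The first sum runs over nearest-neighbor pairs. When $\xi\equiv-1$ we write $\mu^-_F$. These measures increase with $F$, so $\mu_F^-$ is also defined for infinite $F$, as a limit. The \emph{minus state} is $\mu^-=\mu^-_{\Zd}$. It is the smallest Gibbs measure, and the only one when $h\neq0$ or when $\beta$ is below the critical inverse temperature $\beta_c$. We refer to \cite{FV} for these facts.

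A \emph{cluster} is a connected component of the set of plus sites. We write $A\lr B$ if some cluster meets both $A$ and $B$, and $A\lr\infty$ if some infinite cluster meets $A$. Set
$$\theta(\beta,h)=\mu^-(0\lr\infty),\qquad h_c(\beta)=\inf\{h:\theta(\beta,h)>0\}.$$
The function $\theta$ is non-decreasing in $h$, and comparison with independent site percolation shows that $h_c(\beta)$ is finite. The question is whether plus spins percolate at $h=h_c(\beta)$.

\subsection{Higuchi's theorem and the question in higher dimensions}

The planar case is classical. Coniglio, Nappi, Peruggi and Russo \cite{CNPR} treated zero field, and Higuchi \cite{Hig} proved that $\theta(\beta,h_c(\beta))=0$ for $d=2$ and $\beta<\beta_c$. These proofs use planar duality.

For $d\ge3$, the case $\beta=0$ is already the problem of critical Bernoulli site percolation. Kozma and Nitzan \cite{KN} reduced the Bernoulli problem to a correlation inequality, which was proved in 2026. We refer to \cite{OAI} for bond and site percolation on $\Z^3$, to \cite{Gou} for an exposition and an account of the first proofs, and to \cite{Expl} for a proof by exploration. Jiang, Lang and Sun \cite{JLS} extended the inequality to the edge clusters of the random-cluster model. These results do not cover spin clusters at $\beta>0$. To our knowledge the question was open for every $d\ge3$ and $0<\beta<\beta_c$.

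Let $S_L=\Z^2\times\{-L,\dots,L\}^{d-2}$. We prove the following.

\begin{theorem}\label{main}
Let $(\beta_0,h_0)\ne(\beta_c,0)$ and assume $\theta(\beta_0,h_0)>0$. There exist an integer $L$, a constant $c>0$ and a neighborhood $\mathcal U$ of $(\beta_0,h_0)$ in $[0,\infty)\times\R$ such that, for all $(\beta,h)\in\mathcal U$,
$$\forall x\in S_L\qquad\mu^-_{S_L}(x\lr\infty)\ge c .$$
\end{theorem}

\begin{coro}\label{cor}
\begin{enumerate}
\item For every $\beta\neq\beta_c$, we have $\theta(\beta,h_c(\beta))=0$. This also holds for $\beta=\beta_c$, provided that $h_c(\beta_c)\ne0$.
\item For every $\beta\ge0$, the threshold field of $\mu^-_{S_L}$ tends to $h_c(\beta)$ as $L\to\infty$.
\item In the setting of Theorem~\ref{main}, there are $C,c'>0$ such that every Gibbs measure $\mu$ with parameters in $\mathcal U$ satisfies
$$\forall n\ge1\qquad \mu(0\lr\partial\La_n,\ 0\nlr\infty)\le Ce^{-c'n}.$$
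\item The function $\theta$ is continuous on $\{\beta<\beta_c\}\cup\{h\neq0\}$.
\end{enumerate}
\end{coro}

The theorem also applies in the coexistence region. Aizenman, Bricmont and Lebowitz \cite{ABL} showed that in high dimensions the minority spins percolate at $h=0$ for some $\beta>\beta_c$. By Theorem~\ref{main} the set of such $\beta$ is open, so the minority spins do not percolate at its supremum.

\subsection{Strategy of the proof}

We use the idea by which Garet and Marchand \cite{GM}, following Bezuidenhout and Grimmett \cite{BG}, showed that the critical branching random walk in random environment dies out. Survival is characterized by a local condition, and a local condition withstands a small perturbation.

Fix $(\beta_0,h_0)$ as in Theorem~\ref{main} and set $\mathcal N=[0,\beta_0+1]\times[h_0-1,h_0+1]$. We will exhibit a condition $(\mathcal L)$, made of finitely many strict inequalities for measures $\mu^-_F$ with $F$ finite, and integers $k,L$, such that:
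\begin{itemize}
\item[$(C_1)$] $(\mathcal L)$ holds at $(\beta_0,h_0)$;
\item[$(C_2)$] at every $(\beta,h)\in\mathcal N$ where $(\mathcal L)$ holds, $\mu^-_{S_L}(\La_k\lr\infty)\ge c_0$, with $c_0>0$ an absolute constant.
\end{itemize}
Finite-volume probabilities are continuous in $(\beta,h)$, so $(\mathcal L)$ holds on a neighborhood of $(\beta_0,h_0)$. The FKG inequality, finite energy and invariance under the translations of $\Z^2$ let us replace $\La_k$ by any $x\in S_L$. This gives Theorem~\ref{main}.

\begin{proof}[Proof of Corollary~\ref{cor}]
Since $\mu^-_{S_L}$ is dominated by $\mu^-$, the theorem shows that percolation at $(\beta,h)\neq(\beta_c,0)$ implies percolation at a smaller field. This gives (1). For (2), apply the theorem at fields $h\ne0$ decreasing to $h_c(\beta)$.

For (3), let $\ell=2L+1$. Let $E_j$ be the event that the cluster of $0$ inside $\{x_d\le j\ell\}$ is finite and meets $\{x_d=j\ell\}$. Given the spins in this half-space, the law in the layer $\{j\ell<x_d\le(j+1)\ell\}$ dominates every translate of $\mu^-_{S_L}$ that fits in the layer. Hence $\mu(E_{j+1})\le(1-c)\mu(E_j)$. A finite cluster of $0$ that meets $\{x_d\ge n\}$ forces $E_{\lfloor n/\ell\rfloor}$. The other coordinate directions are handled in the same way.

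For (4), the Gibbs measure is unique on this region, so $\mu^-(0\lr\partial\La_n)$ is continuous there. Its decreasing limit $\theta$ is upper semicontinuous, hence continuous where it vanishes. Where $\theta>0$, the convergence is locally uniform by (3).
\end{proof}

In \cite{BG,GM}, the construction restarts from a seed by the Markov property in time. Here there is no time direction, and the sprinkling of Grimmett and Marstrand \cite{GrM} is not available at the threshold. As in \cite{KN}, the restart is replaced by a gluing inequality. We prove one for spin clusters in the next section.

\section{Notations and a gluing inequality}

In this section $G=(V,E)$ is a finite graph, and $\mu$ is an Ising measure on $\{-1,+1\}^V$ with arbitrary couplings $J_e\ge0$ and fields $h_x\in[-\infty,+\infty]$. An infinite field freezes the spin. Such a measure satisfies the FKG inequality and is stochastically increasing in the fields. Each $\mu^\xi_F$, restricted to a large box, is of this form.

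For $O\subset V$, let $C(O)$ be the union of the clusters that meet $O$. For $K\subset V$, let $\partial K$ be the set of neighbors of $K$ that lie outside $K$.

\begin{propo}\label{glue}
Let $O,A,T\subset V$, with $A\ne\varnothing$ and $\mu(O\nlr T)>0$. If $\mu(a\lr T\mid O\nlr T)\ge\eta>0$ for every $a\in A$, then
$$\mu(O\nlr A\cup T)\ge\mu(O\nlr T)^{1+4/\eta^3}.$$
\end{propo}

The exponent does not depend on $G$ or on the size of $A$. The proof reveals $C(O)$ one site at a time and checks that a certain function stays nonnegative. Like the proof in \cite{Gou}, it uses conditional association. The next lemma and its proof adapt van den Berg, H\"aggstr\"om and Kahn \cite{BHK} to spin clusters.

\begin{lemma}\label{bhk}
Let $O,Y\subset V$ with $\mu(O\nlr Y)>0$. Under $\nu=\mu(\cdot\mid O\nlr Y)$, any two non-decreasing functions of $C(O)$ have nonnegative covariance.
\end{lemma}

\begin{proof}
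Write $C=C(O)$ and $C'=C(Y)$. Under $\nu$, given $C'=K$, all spins of $(\partial K\cup Y)\setminus K$ are minus. By the Markov property, $C$ then has the law of $C(O)$ under the Ising measure in which $K\cup\partial K\cup Y$ is frozen to minus. This measure satisfies the FKG inequality and decreases with $K$. The same holds with the roles of $C$ and $C'$ exchanged. So the operator $Pf=\nu[\,\nu[f(C)\mid C']\mid C\,]$ preserves non-decreasing functions. For non-decreasing $f$ and $g$,
$$\Cov_\nu(f,g)=\nu\big[\Cov_\nu(f,g\mid C')\big]+\Cov_\nu(Pf,g)\ge\Cov_\nu(Pf,g).$$
From every state, the Markov chain with kernel $P$ moves with positive probability to the smallest possible value of $C$. Hence $P^nf\to\nu[f]$, and iterating the inequality gives the result.
\end{proof}

Let $\mathcal X$ be the convex set of vectors $X=(z_0,\dots,z_n,y_1,\dots,y_n)$ with $1\ge z_0\ge\dots\ge z_n>0$ and $0\le y_j\le z_0$. On $\mathcal X$, define
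$$\Phi(X)=4\log\frac1{z_0}-\sum_{j=1}^n\Big(1-\frac{y_j}{z_0}\Big)^3\log\frac{z_{j-1}}{z_j}.$$

\begin{lemma}\label{bellman}
Let $X^-,X^+\in\mathcal X$ satisfy
$$1\ge\frac{z_0^+}{z_0^-}\ge\frac{z_1^+}{z_1^-}\ge\dots\ge\frac{z_n^+}{z_n^-}\qquad\text{and}\qquad y_j^+\le y_j^-\quad(1\le j\le n).$$
If $\Phi(X^-)\ge0$ and $\Phi(X^+)\ge0$, then $\Phi\ge0$ on the segment $[X^-,X^+]$.
\end{lemma}

\begin{proof}
For $u\ge0$, let $X=X^++e^{-u}(X^--X^+)$, so that $dX/du=X^+-X$. Set
$$r_j=\frac{z_j^+}{z_j},\qquad \rho=r_0,\qquad \ell_j=\log\frac{z_{j-1}}{z_j}\ge0,\qquad g_j=1-\frac{y_j}{z_0}\in[0,1].$$
Let $\ell_j^+,g_j^+,\Phi^+$ be the values at $X^+$. The assumptions give $1\ge r_0\ge\dots\ge r_n>0$ and $y_j\ge y_j^+$. The latter reads
\begin{equation}\label{gj}
g_j\le 1-\rho+\rho g_j^+ .
\end{equation}
Direct computation gives
$$(\log z_0)'=\rho-1,\quad \ell_j'=r_{j-1}-r_j,\quad g_j'=\rho(g_j^+-g_j),\quad \ell_j^+=\ell_j+\log\frac{r_{j-1}}{r_j}.$$
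By convexity, $3g_j^2(g_j^+-g_j)\le(g_j^+)^3-g_j^3$. Therefore
\begin{align*}
\Phi'&\ge4(1-\rho)-\sum_j(r_{j-1}-r_j)g_j^3-\rho\sum_j\ell_j\big((g_j^+)^3-g_j^3\big),\\
\Phi^+-\Phi&=-4\log\rho-\sum_j(g_j^+)^3\log\frac{r_{j-1}}{r_j}-\sum_j\ell_j\big((g_j^+)^3-g_j^3\big).
\end{align*}
The terms in $\ell_j$ cancel when we combine these two lines:
\begin{equation}\label{drift}
\Phi'-\rho(\Phi^+-\Phi)\ge4(1-\rho+\rho\log\rho)-\rho\sum_j\int_{r_j/\rho}^{r_{j-1}/\rho}\Big(g_j^3-\frac{(g_j^+)^3}{t}\Big)dt .
\end{equation}
The intervals of integration lie in $(0,1]$ and have disjoint interiors.

If $\rho=1$, the integrands are nonpositive by \eqref{gj}. If $\rho<1$, we use the convexity inequality $(a+b)^3\le a^3/\kappa^2+b^3/(1-\kappa)^2$, for $a,b\ge0$ and $\kappa=\rho\sqrt t$. With \eqref{gj}, it yields
$$g_j^3-\frac{(g_j^+)^3}{t}\le\frac{(1-\rho)^3}{(1-\rho\sqrt t)^2}.$$
Now $\int_0^1(1-\rho\sqrt t)^{-2}dt\le2\int_0^1(1-\rho s)^{-2}ds=2/(1-\rho)$. So the sum in \eqref{drift} is at most $2(1-\rho)^2$. Since $1-\rho+\rho\log\rho\ge(1-\rho)^2/2$, the right-hand side of \eqref{drift} is nonnegative in both cases.

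Thus $\Phi'\ge\rho(\Phi^+-\Phi)\ge-\rho\Phi$. As $\Phi\ge0$ at $u=0$, it stays nonnegative for all $u$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{glue}]
Write $A=\{a_1,\dots,a_n\}$ and fix $s\in(0,1)$. Attach a new pendant vertex to each site of $T$, and call $Y_0$ the set of these vertices. Attach a further pendant vertex $a_j^*$ to each $a_j$. The new edges have coupling $0$, and the new spins are independent and equal to plus with probability $s$. Let $Y_j=Y_0\cup\{a_1^*,\dots,a_j^*\}$. Define $X(\mu)\in\mathcal X$ by
$$z_j=\mu(O\nlr Y_j),\qquad y_j=\mu(O\nlr Y_0,\ a_j\nlr Y_0).$$
We claim that $\Phi(X(\mu))\ge0$ for every Ising measure $\mu$ on $G$. We argue by induction on the number of sites of $V$ with a finite field. Let $K\subset V$ be the value of $C(O)$ when the only plus sites are those with field $+\infty$.

Suppose first that no site of $V$ in $O\cup\partial K$ has a finite field. Then $C(O)\cap V=K$ almost surely. If $a_j\notin K$, then $z_j=z_{j-1}$. If $a_j\in K$, then $y_j=z_0$. All terms of the sum in $\Phi$ vanish, so $\Phi\ge0$.

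Otherwise, pick $x\in V\cap(O\cup\partial K)$ with a finite field. Let $p=\mu(\sigma_x=+1)$, and let $X^\pm$ be the vectors obtained by freezing $\sigma_x$ to $\pm1$. Then $X(\mu)=(1-p)X^-+pX^+$, and $\Phi(X^\pm)\ge0$ by induction. The FKG inequality gives $z_0^+\le z_0^-$ and $y_j^+\le y_j^-$.

Almost surely $\{\sigma_x=+1\}=\{x\in C(O)\}$. This event is increasing in $C(O)$, while $\{O\nlr Y_j\}$ is decreasing in $C(O)$. By Lemma~\ref{bhk} with $Y=Y_{j-1}$, the quantity
$$\mu(\sigma_x=+1\mid O\nlr Y_j)=\frac{pz_j^+}{pz_j^++(1-p)z_j^-}$$
is non-increasing in $j$. Hence so is $z_j^+/z_j^-$, and Lemma~\ref{bellman} proves the claim.

The claim implies
$$\min_j(1-y_j/z_0)^3\,\log(z_0/z_n)\le4\log(1/z_0).$$
As $s\to1$, we have $z_0\to\mu(O\nlr T)$, $z_n\to\mu(O\nlr A\cup T)$ and $1-y_j/z_0\to\mu(a_j\lr T\mid O\nlr T)$. The proposition follows.
\end{proof}

\subsection*{Relays} We return to $\Zd$, where the inequality is used in the following form. Write $W^{+R}=\bigcup_{x\in W}\La_R(x)$.

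\begin{lemma}\label{relay}
For every $\epsilon\in(0,1)$ and $k\ge0$, there exist $\delta=\delta(\epsilon,k)\in(0,1)$ and $R=R(\epsilon,k)$ with the following property. Let $\mu=\mu^\xi_F$ have parameters in $\mathcal N$, with $F$ finite and $\xi$ having finitely many plus sites. Let $O,W,T$ be nonempty finite sets with $W^{+R}\subset F\setminus O$. If
$$\mu(O\nlr W)\le\delta\qquad\text{and}\qquad\forall x\in W^{+R}\quad\mu(\La_k(x)\nlr T)\le\epsilon/2,$$
then $\mu(O\nlr T)\le\epsilon$.
\end{lemma}

\begin{proof}
There is $b\in(0,1)$, depending only on $k$, $d$ and $\mathcal N$, such that any box $\La_k(x)\subset F$ is entirely plus with probability at least $b$, whatever the other spins. Set $\delta=\frac12\epsilon^{1+32|\La_k|^3}$. Choose $I\ge1$ with $(1-b)^I\le\delta$, and set $R=(2k+1)I$.

Assume that $\mu(O\nlr T)>\epsilon$. Then $\mu(\La_k(x)\lr T\mid O\nlr T)\ge1/2$ for every $x\in W^{+R}$. So each of these boxes meets the set
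$$A=\big\{a:\ \mu(a\lr T\mid O\nlr T)\ge1/(2|\La_k|)\big\}.$$
Proposition~\ref{glue} gives $\mu(O\nlr A)>2\delta$.

For $0\le i\le I$, let $B_i=W^{+(2k+1)i}$, and let $C_i$ be the value of $C(O)$ computed in $\Zd\setminus B_i$. Let $E_i$ be the event that $C_i$ is adjacent to $B_i$ and does not meet $A$. It depends only on the spins off $B_i$. The event $\{O\lr W,\ O\nlr A\}$ implies every $E_i$.

On $E_i$, with $i\ge1$, pick $z\in B_i$ adjacent to $C_i$. It lies at distance exactly $(2k+1)i$ from $W$. Move each coordinate of $z$ by $k$ steps, or until it agrees, towards a nearest point of $W$. The resulting point $x$ satisfies $z\in\La_k(x)\subset B_i\setminus B_{i-1}$. If $\La_k(x)$ is entirely plus, then $C_{i-1}$ meets $A$ and $E_{i-1}$ fails.

Conditioning successively on the spins off $B_1,\dots,B_I$, we get $\mu(O\lr W,\ O\nlr A)\le(1-b)^I\le\delta$. Hence $\mu(O\nlr W)>\delta$, a contradiction.
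\end{proof}

\section{Construction of the block event}

\subsection*{Outline of proof}

Let $\theta_k=\mu^-(\La_k\lr\infty)$ at $(\beta_0,h_0)$. Since $\mu^-$ is ergodic and percolates, $\theta_k\to1$. We choose constants in the following order.
\begin{itemize}
\item $\epsilon>0$ is such that $1-8\epsilon$ exceeds the critical probability of site percolation on $\Z^2$.
\item $k_1$ satisfies $\theta_{k_1}>1-\epsilon/2$. Set $\delta_1=\delta(\epsilon,k_1)$ and $R_1=R(\epsilon,k_1)$.
\item $k_2$ satisfies $\theta_{k_2}>1-\delta_1/2$. Set $\delta_2=\delta(\delta_1,k_2)$ and $R_2=R(\delta_1,k_2)$.
\item $K\ge1$ is an integer with $(1-\delta_2)^K\le\epsilon$.
\end{itemize}
The last parameter is an integer $s\ge2\max(k_1,R_1,R_2)$. We set $n=Ks$ and $t_j=3n+js$.

Identify $\Z^2$ with $\Z^2\times\{0\}^{d-2}$. For $v\in\Z^2$, let $Q_v=\La_{3n}(8nv)$ and $M_v=\La_n(8nv)$. For a neighbor $w=v+e$ of $v$ in $\Z^2$, write the points of $\Zd$ as $8nv+te+y$ with $y\perp e$. The \emph{corridor} between $v$ and $w$ is $\{3n<t<5n,\ |y|\le2n\}$. The boxes $Q_v$ and the corridors are pairwise disjoint subsets of $S_{3n}$. For $0\le j\le K$, set
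\begin{align*}
N_{vw}&=\{3n<t<5n,\ |y|\le n\},& N^j_{vw}&=\{3n<t\le t_j,\ |y|\le n\},\\
W^j_{vw}&=\{t=t_j,\ |y|\le n\},& D^j_{vw}&=\{t_j<t<5n,\ |y|\le2n\}\cup Q_w .
\end{align*}
Condition $(\mathcal L)$ consists of the following inequalities, for $v=0$ and $w=e_1$:
\begin{align}
\mu^-_{Q_v\cup N_{vw}}\big(\La_{k_1}(x)\nlr W^K_{vw}\big)&<\epsilon/2&&\text{for } x\in\La_{2n}(8nv),\label{L1}\\
\mu^-_{D^j_{vw}}\big(\La_{k_2}(x)\nlr M_w\big)&<\delta_1/2&&\text{for } 0\le j<K,\ x\in(W^{j+1}_{vw})^{+R_2}.\label{L2}
\end{align}
By symmetry, they then hold for all pairs of neighbors $v,w$.

\begin{propo}\label{block}
For $s$ large enough, $(\mathcal L)$ satisfies $(C_1)$ and $(C_2)$, with $k=k_1$ and $L=3n$.
\end{propo}

\subsection{Some properties of the minus state}

In this subsection and the next, the parameters are $(\beta_0,h_0)$. The following lemma is the only place where we use $(\beta_0,h_0)\ne(\beta_c,0)$.

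\begin{lemma}\label{mix}
There are $C,c>0$ such that, whenever $\Delta^{+r}\subset F$, the laws of $\sigma|_\Delta$ under $\mu^-_F$ and $\mu^-$ are at total variation distance at most $C|\Delta|e^{-cr}$.
\end{lemma}

\begin{proof}
Couple $\mu^-_F$ and $\mu^-$ monotonically. At a site $x\in\Delta$, the two spins differ with probability at most
$$m_r=\mu^-(\sigma_0=+1)-\mu^-_{\La_r}(\sigma_0=+1).$$
So it suffices to show that $m_r$ decays exponentially.

For $h_0\ne0$, this follows from the exponential weak mixing proved by Ott \cite{Ott}: the influence of the boundary condition of $\La_r$ on $\sigma_0$ is exponentially small in $r$.

For $h_0=0$, flip all spins and work in the plus state $\langle\cdot\rangle^+$. Condition the sites $y\in\partial\La_{r+1}$ to be plus, one at a time. Each step raises the mean of $\sigma_0$ by $\Cov(\sigma_0,\sigma_y)/(2P(\sigma_y=+1))$, computed in the current measure. The denominator is at least $1$. By the GHS inequality \cite{GHS}, the numerator is at most the truncated correlation $\langle\sigma_0;\sigma_y\rangle^+$. Hence
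$$2m_r\le\sum_{y\in\partial\La_{r+1}}\langle\sigma_0;\sigma_y\rangle^+.$$
These correlations decay exponentially in $|y|$, by \cite{ABF} for $\beta_0<\beta_c$ and by \cite{DGR} for $\beta_0>\beta_c$.
\end{proof}

A \emph{face orthant} of the cube $[-r,r]^d$ is one of the $d2^d$ images of $\{r\}\times[0,r]^{d-1}$ under the symmetries of the cube. Lattice cubes and translated cubes are treated likewise.

\begin{lemma}\label{orthant}
For $m<r$ and every face orthant $W$ of $\La_r$,
$$\mu^-(\La_m\nlr W\text{ inside }\La_r)\le(1-\theta_m)^{1/(d2^d)}.$$
\end{lemma}

\begin{proof}
These $d2^d$ decreasing events have the same probability, and together they imply $\La_m\nlr\infty$. Apply the FKG inequality.
\end{proof}

\begin{lemma}\label{unique}
Let $k\le m$ and $\alpha>0$. For $M$ large, the following event $\mathcal E_M$ has $\mu^-$-probability at least $\theta_k-\alpha$: we have $\La_k\lr\partial\La_M$, and all sites of $\La_m$ connected to $\partial\La_M$ are connected to each other inside $\La_M$.
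\end{lemma}

\begin{proof}
The measure $\mu^-$ is translation invariant and has finite energy, so there is at most one infinite cluster \cite{BK}. Almost surely on $\{\La_k\lr\infty\}$, the event $\mathcal E_M$ therefore occurs for all large $M$.
\end{proof}

\subsection{From percolation to local events}

The next lemma steers a cluster through an arbitrary macroscopic domain. The size $k$ of the starting box does not depend on the domain, which is why $K$ could be chosen after $k_2$. For $\Omega\subset\R^d$, we write $n\Omega$ for $n\Omega\cap\Zd$.

\begin{lemma}\label{steer}
Let $\Omega\subset\R^d$ be bounded, open and connected. Let $U\subset\Omega$ be open and nonempty, and let $\mathcal K\subset\Omega$ be compact. For every $k\ge0$,
$$\liminf_{n\to\infty}\ \min_{x\in n\mathcal K}\ \mu^-_{n\Omega}\big(\La_k(x)\lr nU\big)\ge\theta_k .$$
\end{lemma}

\begin{proof}
Write $\mu_n=\mu^-_{n\Omega}$, and fix a closed cube $\mathcal T\subset U$. Call a point $x\in\Omega$ \emph{good} if
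\begin{equation}\label{good}
\liminf\mu_n\big(\La_k(x_n)\lr nU'\big)\ge\theta_k
\end{equation}
for every $k$, every open set $U'$ with $\mathcal T\subset U'\subset\Omega$, and all $x_n\in\Zd$ such that $x_n/n\to x$ along a sequence $n\to\infty$. Points of $\mathcal T$ are good, by Lemma~\ref{mix}.

\smallskip
\emph{Step 1. If $x+[-r,r]^d\subset\Omega$, and some face orthant $\mathcal F$ of this cube consists of good points, then $x$ is good.}

We may assume $x\notin\mathcal T$. Shrinking $U'$, we may also assume $x\notin\overline{U'}$. Let $W_n$ be the face orthant of $\La_{\lfloor rn\rfloor}(x_n)$ that corresponds to $\mathcal F$. Fix $k$ and $\alpha\in(0,1)$. Choose $k'$ with $\theta_{k'}>1-\alpha/2$, and let $\delta=\delta(\alpha,k')$ and $R=R(\alpha,k')$. Choose $m\ge k$ with $(1-\theta_m)^{1/(d2^d)}<\delta$.

By Lemmas~\ref{orthant} and~\ref{mix}, $\mu_n(\La_m(x_n)\nlr W_n)\le\delta$ for large $n$. Since $\mathcal F$ is compact and its points are good, for large $n$ we also have
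$$\forall y\in W_n^{+R}\qquad\mu_n(\La_{k'}(y)\nlr nU')\le\alpha/2 .$$
Lemma~\ref{relay} gives $\mu_n(\La_m(x_n)\nlr nU')\le\alpha$.

Take $M$ as in Lemma~\ref{unique}. For large $n$, the set $nU'$ is disjoint from $\La_M(x_n)$. So $\La_k(x_n)\lr nU'$ as soon as $\La_m(x_n)\lr nU'$ and the translate of $\mathcal E_M$ by $x_n$ occurs. By Lemma~\ref{mix}, the left-hand side of \eqref{good} is at least $\theta_k-2\alpha$. Letting $\alpha\to0$ completes Step~1.

\smallskip
\emph{Step 2. Sliding a cube.}

Suppose that $c+[-a,a]^d$ consists of good points and that $c+[-3a,3a]^d\subset\Omega$. Let $0<r\le a$, let $e$ be one of the vectors $\pm e_i$, and let $x\in c+re+[-a,a]^d$. Consider the face of $x+[-r,r]^d$ centered at $x-re$, and in each remaining coordinate take the half that points towards $c$. This face orthant lies in $c+[-a,a]^d$. By Step~1, the whole cube $c+re+[-a,a]^d$ consists of good points.

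Now let $x\in\Omega$. Join a point $c\in U$ to $x$ by a polygonal path in $\Omega$ with axis-parallel segments. Choose $a$ so small that the closed $3a$-neighborhood of the path lies in $\Omega$ and that $\mathcal T=c+[-a,a]^d\subset U$. Sliding this cube along the path shows that \eqref{good} holds at $x$ with $U'=U$. This is true for every $x\in\Omega$, and the lemma follows by compactness of $\mathcal K$.
\end{proof}

\subsection{Proof of Proposition~\ref{block}}

\subsubsection{Proof of $(C_1)$}

Use the coordinates $(t,y)$ for $v=0$ and $w=e_1$. For \eqref{L1}, apply Lemma~\ref{steer} with
$$\Omega=(-3,3)^d\cup\{0<t<5,\ |y|<1\},\qquad U=\{4<t<5,\ |y|<1\},$$
and $\mathcal K=[-2,2]^d$. We have $n\Omega\subset Q_v\cup N_{vw}$, and any path in this set from $Q_v$ to $nU$ meets $W^K_{vw}$.

For \eqref{L2}, apply the lemma for each $j<K$ with
\begin{gather*}
\Omega=\{3+j/K<t<8,\ |y|<2\},\qquad U=\{7<t<8,\ |y|<1\},\\
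\mathcal K=\Big\{\Big|t-3-\frac{j+1}K\Big|\le\frac1{2K},\ |y|\le1+\frac1{2K}\Big\}.
\end{gather*}
Here $n\Omega\subset D^j_{vw}$, $nU\subset M_w$ and $(W^{j+1}_{vw})^{+R_2}\subset n\mathcal K$.

Since $\mu^-_F$ increases with $F$, the choice of $k_1$ and $k_2$ gives \eqref{L1} and \eqref{L2} for $s$ large enough.

\subsubsection{Proof of $(C_2)$}

Let $(\beta,h)\in\mathcal N$ satisfy $(\mathcal L)$, and set $O=\La_{k_1}$. We explore a sample of $\mu^-_{S_{3n}}$. The scheme is that of Kozma and Nitzan \cite{KN}, which builds on \cite{GrM}: a corridor is revealed slice by slice, until the conditional probability of reaching the next box is high. Monotonicity in the boundary condition takes the place of independence.

At any stage, let $\xi$ be the configuration that equals the revealed spins where they are known, and minus elsewhere. It increases during the exploration. For any finite unrevealed set $F\subset S_{3n}$, the conditional law of the sample dominates $\mu^\xi_F$.

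Sites of $\Z^2$ are examined one at a time, starting with $0$. Each site $v$ to be examined comes with a reserved set $F_v\supset Q_v$, and $F_0=Q_0$. Let $\xi$ be the configuration just before $v$ is examined. We first reveal $F_v$. Then we treat separately each neighbor $w$ of $v$ that has not been examined. For $0\le j\le K$, let $\xi_j$ be obtained from $\xi$ by inserting the spins of $F_v\cup N^j_{vw}$. We reveal $N^0_{vw},\dots,N^{K-1}_{vw}$ in turn, and stop at the first $j$ such that
\begin{equation}\label{test}
\mu^{\xi_j}_{D^j_{vw}}(O\lr M_w)\ge1-\delta_1 .
\end{equation}
The site $v$ is \emph{open} if such a $j<K$ exists for each of these neighbors. In that case, each such $w$ that has no reserved set yet receives $F_w=D^j_{vw}$. The next site examined is the first unexamined neighbor of an open site, in a fixed order.

A box is revealed only when its site is examined, and a corridor only when one of its two ends is. So when $v$ is about to be examined, $F_v$ is unrevealed, and so are $Q_w$ and the corridor from $v$ to $w$ for every unexamined neighbor $w$. As $\xi$ increases, \eqref{test} shows that at that moment
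\begin{equation}\label{inv}
\mu^\xi_{F_v}(O\nlr M_v)\le\delta_1\qquad\text{if }v\neq0 .
\end{equation}

We claim that, given the past, $v$ is open with probability at least $1-8\epsilon$. Fix an unexamined neighbor $w$, drop the indices $vw$, and let $\mu=\mu^\xi_{F_v\cup N}$. The event that \eqref{test} holds for some $j<K$ is increasing in the spins of $F_v\cup N$. So it is enough to show that its $\mu$-probability is at least $1-2\epsilon$.

For $1\le j\le K$, let $H_j$ be the event that $O\lr W^j$ in $\xi_j$. Under $\mu$, a path of plus sites from $O$ can enter $N$ only through $Q_v$. Hence $\{O\lr W^K\}=H_K\subset\dots\subset H_1$.

\smallskip
\emph{The far slice is reached.} The measure $\mu$ dominates $\mu^-_{Q_v\cup N}$. For $v=0$, inequality \eqref{L1} gives $\mu(H_K)\ge1-\epsilon$ directly. For $v\ne0$, apply Lemma~\ref{relay} to $\mu$, with $W=M_v$ and $T=W^K$. Its assumptions follow from \eqref{inv}, \eqref{L1} and $M_v^{+R_1}\subset\La_{2n}(8nv)\subset F_v\setminus O$. Again $\mu(H_K)\ge1-\epsilon$.

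\smallskip
\emph{Each failed test has a cost.} Suppose that \eqref{test} fails at $j$. Apply Lemma~\ref{relay} to $\mu^{\xi_j}_{D^j}$, with constants $(\delta_1,k_2)$ and with $W=W^{j+1}$, $T=M_w$. We have $W^{+R_2}\subset D^j\setminus O$, and the second assumption of the lemma holds by \eqref{L2}. The conclusion fails, so the first assumption fails too:
$$\mu^{\xi_j}_{D^j}(O\lr W^{j+1})<1-\delta_2 .$$
Given $\xi_j$, the measure $\mu$ becomes $\mu^{\xi_j}_{N\setminus N^j}$. This is dominated by $\mu^{\xi_j}_{D^j}$, because $N\setminus N^j\subset D^j$ and $\xi_j$ is minus on $D^j$. So $\mu(H_{j+1}\mid\xi_j)\le1-\delta_2$ whenever \eqref{test} fails at $j$. By successive conditioning,
$$\mu\big(H_K,\ \eqref{test}\text{ fails for all }j<K\big)\le(1-\delta_2)^K\le\epsilon .$$

\smallskip
Together, the two estimates show that all tests fail with $\mu$-probability at most $2\epsilon$. There are at most four neighbors $w$, so the claim follows.

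By the claim, the set of open sites dominates the cluster of the origin in site percolation on $\Z^2$ with parameter $1-8\epsilon$ (see \cite[Lemma~1]{GrM}). With probability at least some absolute constant $c_0>0$, infinitely many sites are therefore examined. For each examined $w\ne0$, the probability in \eqref{test} was positive. So $O$ is connected, through revealed plus sites, to a site adjacent to $F_w$. Hence $C(O)$ is infinite, which proves $(C_2)$. \qed

\medskip
Our method does not cover the point $(\beta_c,0)$, where Lemma~\ref{mix} is not available. If $h_c(\beta_c)\neq0$, which we do not prove, then Corollary~\ref{cor}(1) holds at every temperature.

\end{document}
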